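\documentclass{amsart}
\usepackage{amssymb}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\tw}{\tilde\omega}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Superexponential growth for planar Euler flows]{The Gradient of a Smooth Compactly Supported Planar Vorticity Can Grow Superexponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{76,35}
\keywords{Euler equations, small scale creation, Sadovskii dipole, essential spectrum}

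\begin{abstract}
We construct a solution of the incompressible Euler equations in the whole plane whose vorticity is infinitely smooth and compactly supported, and whose vorticity gradient is at least $t^{ct}$, $c>0$, at every large time $t$.
\end{abstract}
\maketitle

\section{Introduction}

This paper settles the question whether a smooth, compactly supported vorticity in the plane can create small scales at an exponential rate for all time. We show that it can, and that the rate can exceed every exponential. No boundary and no force are involved.

The vorticity gradient of a two-dimensional ideal fluid grows at most double exponentially, and this rate is attained at a boundary \cite{KS}. On the torus, superlinear growth is known for smooth data \cite{D} and exponential growth for $C^{1,\alpha}$ data \cite{Z}. For data in $C_c^\infty(\mathbb R^2)$, linear growth was proved in \cite{CJ}, and the best bound in the literature known to us is $\limsup\|\nabla\omega(t)\|_\infty/(t\log t)=\infty$, see \cite{JYZ}. Using infinitely many vortices placed farther and farther apart, Chen and Zhang \cite{CZ} recently obtained lower bounds of the form $e^{o(t)}$ for data of finite energy and noncompact support, and double exponential growth for data of infinite energy.

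We consider
\begin{equation}\label{Euler}
\partial_t\omega+u\cdot\nabla\omega=0,\qquad u=\nabla^\perp(-\Delta)^{-1}\omega,\qquad \nabla^\perp=(\partial_y,-\partial_x),
\end{equation}
for vorticities odd in $x$ and in $y$. Our solution is close to two Sadovskii dipoles moving apart; such a dipole is a traveling pair of touching patches of opposite signs. Each dipole feels a strain of order $t^{-3}$ from the other, and therefore sheds fluid at a rate of order $t^{-3}$. As long as the shedding never stops, the rear stagnation point is surrounded by uniform vorticity up to distances of about $t^{-3/2}$, apart from a thin transition layer along the axis. At larger distances it sees a right angle. This angle produces a strain of order $\log t$, as in \cite{BC,KS}, which compresses the transition layer to thickness $t^{-ct}$.

The linear part of our proof that the shedding never stops has features in common with the work of Shvidkoy and Latushkin \cite{SL}. They treat the linearized Euler operator as advection plus a compact term. In a long thin flow box around an orbit of a hyperbolic point advection is just a derivative $\partial_s$, so the essential spectrum is governed by the behavior of a weight along the orbit. In \cite{SL} this fills a vertical band with spectrum. We take a flow box around the orbit joining the two stagnation points of the dipole, and choose a weight that removes the essential spectrum from the closed right half-plane, as is done for solitary waves in \cite{PW}. The nonlinear argument takes place in the same flow box. It propagates a two-point inequality between fluid particles, in the spirit of \cite{KNV}, and uses no bound on derivatives of the vorticity.

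The closest earlier construction is that of del Pino, Juneman, Musso and Wei \cite{DJMW}. They realize the eroding dipole of \cite{CGV} by axisymmetric vortex patches with $H^4$ boundary. The linearization in the variable $s$, its decay in a weighted space modulo finitely many oscillating modes, and the selection of these modes by a degree argument all appear there. We prove the version of the linear theory that we need. The monotonicity of the impulse in a quadrant is from \cite{ISG}, and separating odd-odd dipoles were studied in \cite{CJY}.

Points of $\mathbb H=\{y>0\}$ are written $X=(x,y)$ and $Y=(x',y')$, and $\bar Y=(x',-y')$. Both the Dirichlet Green function $\frac1{2\pi}\log(|X-\bar Y|/|X-Y|)$ and its integral operator are denoted by $G$. The notation $a\lesssim b$ means $a=O(b)$, and $a\approx b$ means $a\lesssim b\lesssim a$. We often use the standard bounds
\begin{equation}\label{std}
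|\nabla_XG|\lesssim \frac{y'}{|X-Y|^2},\qquad |\nabla Gf|\lesssim\|f\|_1^{1/2},\qquad |\partial_xGf|\lesssim y\log\frac1y,
\end{equation}
where $|f|\le1$, and in the last one $\|f\|_1\lesssim1$ and $y\le1/2$.

\section{Results}

We rely on two facts about the Sadovskii dipole.

\begin{enumerate}
\item[(i)] (\cite{HT}, \cite[Prop.~1.1]{DMW}) There are $W>0$ and an even function $F\in C[-1,1]$, smooth and positive on $(-1,1)$, nonincreasing on $[0,1]$, with $F(1)=0$, such that for $\Omega=\{0<y<F(x)\}$ the function $\Psi=G1_\Omega-Wy$ vanishes on $\Gamma=\partial\Omega\cap\mathbb H$.
\end{enumerate}
By the maximum principle and Hopf's lemma, $\Omega=\{\Psi>0\}$, and $\Gamma$ is an orbit of $U=\nabla^\perp\Psi$ running from the front point $P_-=(1,0)$ to the rear point $P_+=(-1,0)$. Let $s$ be the time along this orbit. For functions on $\Gamma$ put
$$\ip\eta\zeta=\int\eta\bar\zeta\,ds,\qquad K\eta=G(\eta\,ds)|_\Gamma,\qquad L=1-K.$$
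\begin{enumerate}
\item[(ii)] (\cite[Thm.~1]{DMW}, in the form given in \cite[\S2.3, Prop.~3.5, Lemma~3.8]{DJMW}) The profile in (i) can be chosen so that $\ip{L\eta}\eta>0$ for every nonzero $\eta\in L^2(ds)$ orthogonal to $y$ and to $xy$.
\end{enumerate}
The proof of (ii) in \cite{DMW} is computer assisted. We fix such a profile.

\begin{theorem*}
There is $\omega_0\in C_c^\infty(\mathbb R^2)$ with $\|\omega_0\|_\infty=1$ such that the solution of \eqref{Euler} satisfies
$$\liminf_{t\to\infty}\frac{\log\|\nabla\omega(t)\|_\infty}{t\log t}\ge\frac3{2\pi},\qquad
\liminf_{t\to\infty}\frac{\|\nabla u(t)\|_\infty}{\log t}\ge\frac3{2\pi}.$$
\end{theorem*}

\begin{remark}
The proof shows that every H\"older norm of $\omega$ grows superexponentially. Passing to $\delta\omega(\cdot,\delta t)$ gives superexponential growth from arbitrarily small data in $C_c^\infty$. We do not claim that the growth is generic, and we do not reach the double exponential rate.
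\end{remark}

Parametrize $\Gamma$ as $\gamma(z)$, $z\in\mathbb R$, so that $\nu=dz/ds>0$ and the height $y=y(z)$ of $\gamma(z)$ equals $e^{-|z|}$ for large $|z|$. Put $\xi=x+1$ and
$$\Lambda(r)=\frac2\pi\int_{\Omega\cap\{|X-P_+|>r\}}\frac{\xi y}{|X-P_+|^4}\,dX.$$
Let $\chi_0\in C_c^\infty(-1,1)$ be even and equal to $1$ near $0$. All lemmas are proved in the Appendix.

\begin{lemma}\label{Geo}
As $r=|X-P_+|\to0$,
\begin{equation}\label{Hess}
\Lambda(r)=\Big(\frac1\pi+o(1)\Big)\log\frac1r,\qquad \nabla^2\Psi=\Lambda(r)\big(\nabla^2(\xi y)+o(1)\big).
\end{equation}
The curve $\Gamma$ meets the axis at right angles, and $\nabla\Psi(P_\pm)=0$. We have $\nu\approx1+|z|$, $|\gamma_z|\approx y$, and $|\partial_z^j\nu|\lesssim\nu$, $|\partial_z^j\gamma|\lesssim y$ for $j\ge1$. The function
\begin{equation}\label{Ker}
G(\gamma(z),\gamma(z'))+\tfrac1{2\pi}\chi_0(z-z')\log|z-z'|
\end{equation}
and all its derivatives are $O(e^{-|z-z'|})$. Finally, $U_2\le0$ for $x<0$, and for a small $c_1>0$
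\begin{equation}\label{Wall}
\begin{aligned}
-U_1&\gtrsim|\xi|\log(1+1/|\xi|)&&\text{if }\xi<0,\ y\le c_1|\xi|,\\
U_1&\gtrsim r\log(1+1/r)&&\text{if }y=0,\ r=1-|x|>0.
\end{aligned}
\end{equation}
\end{lemma}

Choose a smooth unit field $\mathbf n(z)$ transversal to $\Gamma$ and horizontal for large $|z|$. Our flow box is
$$\cN=\{\gamma(z)+d\,\mathbf n(z):|d|<c_2y(z)\},$$
with $c_2$ small. On $\cN$ we use the coordinates $z$ and $p=-\Psi$. By Lemma~\ref{Geo}, on each unit interval of $z$ this change of variables is uniformly $C^{1,1}$, once lengths are divided by $y$ and $p$ by $\nu y^2$. Hence
\begin{equation}\label{Box}
U\cdot\nabla z=\nu\big(1+O(|p|/\nu y^2)\big),\qquad dX=\big(1+O(|p|/\nu y^2)\big)\,ds\,dp.
\end{equation}

Put $S=-X\cdot\nabla\Psi|_\Gamma$ and $I=\int_\Omega y\,dX$. Differentiating $G1_\Omega$ along translations and dilations of $\Omega$, and using the divergence theorem, we get
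\begin{equation}\label{Id}
\begin{gathered}
Ly_s=0,\qquad LS=-Wy,\\
\ip{y_s}y=0,\quad\ip{y_s}{xy}=I,\quad\ip Sy=3I,\quad\ip S1=2|\Omega|.
\end{gathered}
\end{equation}
Thus (ii) says that
\begin{equation}\label{Pos}
\ip{L\eta}\eta>0\quad\text{if }\eta\in L^2(ds),\ \ip\eta y=0,\ \eta\notin\mathbb Cy_s.
\end{equation}

The linearized equation for a patch $\{p<\eta(z,t)\}$ is $\partial_t\eta=\cL_0\eta$, where $\cL_0=-\partial_sL$. This operator is nilpotent on the plane $V=\operatorname{span}\{y_s,S\}$. Fix real $g_1,g_2\in C_c^\infty(\cN)$ such that
$$\cL\eta=\cL_0\eta+\ip\eta{g_1}y_s+\ip\eta{g_2}S$$
equals $-\eta$ for $\eta\in V$. The added terms will come from translating and dilating the frame. Put
$$\beta=1/100,\qquad \varpi=e^{\beta z/2}+e^{2\beta z},\qquad \cH=L^2(\varpi^{-2}ds).$$
Let $\cD$ be the class of functions that are $O(y^{0.99})$ together with all their $z$-derivatives. The spectral part of the proof is the following lemma, cf.\ \cite[Thm.~3.9]{DJMW}.

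\begin{lemma}\label{Lin}
The operator $\cL$ generates a semigroup on $\cH$. There are $n\ge0$, real functions $e_j,\zeta_j\in\cD$, $1\le j\le n$, with $\ip{e_j}{\zeta_k}=\delta_{jk}$, and a skew-symmetric matrix $J$, with the following properties. The projection $\Pi=\sum\ip\cdot{\zeta_j}e_j$ commutes with $e^{t\cL}$; $\cL(a\cdot e)=(Ja)\cdot e$ for $a\in\mathbb R^n$; and $e^{t\cL}$ decays exponentially on $\ker\Pi$.

Moreover, $\cL\eta_1=-(xy)_s$ has a real solution which is $O(\min(1,e^{0.99z}))$ together with all its $z$-derivatives, and $\eta_1\to q:=2|\Omega|/3$ as $z\to+\infty$.
\end{lemma}

The inequality $q>0$ expresses that the strained dipole sheds fluid.

\begin{proof}[Proof of the Theorem]
We shall fix, in this order, constants $M$, $\alpha\in(0,1/100]$, $A$, $N$, and a large initial time $t_0$. The letters $c,C,C_0,C_1$ denote positive constants independent of all of these. Constants $C_\alpha$ depend only on $\alpha$, and $C_A,\delta_A$ only on $A$. Constants implied by $O$ and $\lesssim$ may depend on $M,\alpha,A,N$, but not on $t_0$ or $t$. A quantity $o(1)$ tends to zero as $t_0\to\infty$, uniformly in $t\ge t_0$.

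\smallskip
\emph{Step 1: the frame.} The vorticity will be odd in both variables, with values in $[0,1]$ in the first quadrant. Put $\tw(X,t)=\omega((b(t),0)+\lambda(t)X,t)$ for $X\in\mathbb H$. By \emph{the quadrant} we mean $\mathbb H\cap\{x>-b/\lambda\}$.

Let $\chi$ be a smooth radial cut-off, equal to $1$ for $|X|\le c_3$ and to $0$ for $|X|\ge2c_3$. The small constant $c_3$ depends only on $\Omega$ and is fixed in the proof of Lemma~\ref{Size}. Define
$$\psi^{\rm far}=G\big[(1-\chi(\cdot/t))\tw\big],\qquad\sigma=\partial_x\partial_y\psi^{\rm far}(0),\qquad\kappa_i=\int g_i(\tw-1_\Omega)\,dX.$$
The frame is determined by the ordinary differential equations
$$\dot b=\lambda\big(W+\partial_y\psi^{\rm far}(0)-\kappa_1\big),\qquad\dot\lambda=-\kappa_2\lambda,\qquad b(t_0)=Wt_0,\quad\lambda(t_0)=1.$$
Then $\tw$ is transported by $U+v$, where
$$v=\nabla^\perp G(\tw-1_\Omega)+\big(\kappa_1-\partial_y\psi^{\rm far}(0),\,0\big)+\kappa_2X.$$

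\smallskip
\emph{Step 2: the hypotheses to be propagated.} Introduce the scales
\begin{gather*}
\ep=\frac{qI}{4\pi W^3t^3},\qquad\ell=\log\frac1\ep,\qquad y_+=\ep^{1/2},\qquad y_-^{2-\beta}=\ep^{1+\beta/2},\\
z_\pm=\pm\log\frac1{y_\pm},\qquad h(t)=\exp\Big(-t_0-\int_{t_0}^t\big(\Lambda(y_+)-\sqrt\ell\,\big)dt'\Big).
\end{gather*}
Note that $t\le\log(1/h)\lesssim t\log t$. Choose a smooth weight $w(z)>0$ with $w'/w=\beta$ outside a compact set, $w=e^{\beta z}$ for large positive $z$, and
$$B(z):=\nu w'/w\ge A+\beta\nu/2.$$
Put
$$m(z,t)=\tfrac14\ep^{1+\beta/2}w(z),\qquad\theta(z,t)=\big(Nm/\nu y^2\big)^{1/(1-\alpha)}.$$
Then $m(z_+)=\ep/4$, $m(z_-)\approx y_-^2$, and $\ep^2\le\theta\lesssim1/\ell$ on $[z_-,z_+]$. Also $\theta^\alpha\gtrsim\ell^{-2\alpha}$ within a bounded distance of $z_\pm$.

For $\zeta\in\cD$ define on $\cN$ the function $\zeta^\sharp=\zeta(z)\chi_0(d/c_2y)\chi_1(z-z_-)\chi_1(z_+-z)$. Here $\chi_1$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Set
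$$a_j=\int(\tw-1_\Omega)\zeta_j^\sharp\,dX-\sigma\ip{\eta_1}{\zeta_j},\qquad\eta_0=\sigma\eta_1+a\cdot e,\qquad R=\frac{p-\eta_0}m.$$
We use five time-dependent zones in the quadrant:
\begin{align*}
&\text{the floor}&\cB&=\{-y_+\le\xi\le2,\ y\le e^{-\sqrt t}\},\\
&\text{the front}&\cF&=\{y\le y_-,\ |x-x_\Gamma(y)|\le y_-\ell^{-5/4}\},\\
&\text{the arc}&\cA&=\{X\in\cN:\ z_-\le z\le z_+,\ |R|\le1\},\\
&\text{the corner}&\cC&=\{|\xi|\le y_+,\ y\le y_+,\ \ep/2\le-\Psi\le2\ep\},\\
&\text{the wake}&\cW&=\{\xi\le-y_+,\ y\le c_1|\xi|\}.
\end{align*}
Here $x=x_\Gamma(y)$ is the equation of $\Gamma$ near $P_-$. The \emph{layer} $\Sigma(t)$ is the closure of $\{0<\tw<1\}$. It is compact and moves with the fluid. The hypotheses are:
\begin{enumerate}
\item[(H0)] $|a|\le Mt^{-3}$;
\item[(H1)] $\Sigma\subset\cB\cup\cF\cup\cA\cup\cC\cup\cW$;
\item[(H2)] $|R-R'|\le N(|z-z'|+\theta(z))^\alpha$ for any two points of $\Sigma\cap\cA$, with coordinates $(z,R)$ and $(z',R')$;
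\item[(H3)] $y\le h$ on $\Sigma\cap\cB\cap\{|\xi|\le y_+/\ell\}$;
\item[(H4)] $|v_1|\le|U_1|/2$ on $\cW$, $\ |\lambda-1|\le1/10$, $\ |b/Wt-1|\le1/10$.
\end{enumerate}

\smallskip
\emph{Step 3: the data.} Let $a^0\in\mathbb R^n$, $|a^0|\le2Mt_0^{-3}$, and put $\eta^0=(\ep/q)\eta_1+a^0\cdot e$, all scales being taken at $t_0$. Modify $\Omega$ as follows. In $\cN\cap\{z_-\le z\le z_+\}$ replace it by $\{p<\eta^0(z)\}$. In $\{-2y_+\le\xi\le y_+,\ y\le y_+\}$ replace it by $\{-\Psi<\eta^0(z_+)\}$. Then remove the strip $y\le2e^{-2t_0}$. In the quadrant, let $\tw(t_0)$ be the indicator of the resulting set, mollified at the scale $e^{-2t_0}$. Odd reflection gives a datum in $C_c^\infty(\mathbb R^2)$ that depends continuously on $a^0$.

We have
\begin{equation}\label{sigma}
\sigma=\frac2\pi\int\big(1-\chi(Y/t)\big)\frac{x'y'}{|Y|^4}\,\tw\,dY.
\end{equation}
At $t_0$ only the mirror image, centered at $(-2Wt_0,0)$, contributes, so $\sigma=\ep/q+O(t_0^{-4})$. By \eqref{Box},
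\begin{equation}\label{a0}
a(t_0)=a^0+O(t_0^{-4}).
\end{equation}
Hence $R=O(\ep^{0.3})=o(\theta^\alpha)$ on $\Sigma\cap\cA$. Also $|v|\lesssim(\ep\log\ell)^{1/2}=o(|U_1|)$ on $\cW$, by \eqref{std} and \eqref{Wall}. Thus (H1)--(H4) hold at $t_0$ with room to spare.

\smallskip
\emph{Step 4: consequences of the hypotheses.} In this step and the next, assume (H0)--(H4) on $[t_0,T]$. Off $\Sigma$ the function $\tw$ is locally constant in the quadrant, with values $0$ and $1$. By continuity in time, it equals $1$ in the region enclosed by the five zones and $0$ in the region outside them.

For $z_-<z<z_+$ define $R_*(z,t)$ by
$$\eta_0+mR_*=\int(\tw-1_\Omega)\,dp,$$
the integral being over the cross-section of $\cN$ at $z$. Put $R_*=0$ for other $z$. The number $R_*$ lies between the extreme values of $R$ on the part of $\Sigma$ in that cross-section. Therefore $|R_*|\le1$, and for each point $(z,R)$ of $\Sigma\cap\cA$
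\begin{equation}\label{Rstar}
|R_*(z')-R|\le N(|z'-z|+\theta(z))^\alpha,\qquad z_-<z'<z_+.
\end{equation}
Fix $d_0$ with $\Omega\subset\{|X|\le d_0/10\}$, and let $f=(\tw-1_\Omega)1_{\{|X|\le d_0\}}$.

\begin{lemma}\label{Size}
We have $\kappa_i=O(\ep)$, $\lambda=1+o(1)$, $\sigma=(1+o(1))\ep/q$ and $|\dot\sigma|\le Ct^{-4}$. The inequalities {\rm(H4)} are strict. For $|X|\le d_0/2$,
\begin{equation}\label{vdec}
v=\nabla^\perp(Gf+\kappa_1y+\sigma xy+\varphi)+\kappa_2X,\qquad|\nabla\varphi|\le Ct^{-4}.
\end{equation}
Moreover, $\|f\|_1\lesssim\ep\log\ell$, and for $y_\pm\le r\le d_0/4$
\begin{equation}\label{mass}
\int\limits_{|X-P_\pm|\le r}|f|\lesssim\ell^{-2/3}y_\pm^2\Big(\frac r{y_\pm}\Big)^{1/2},\qquad
\sup_{|X-P_\pm|\le r}|v|\lesssim\ell^{-1/3}y_\pm\Big(\frac r{y_\pm}\Big)^{1/4}.
\end{equation}
On $\cW\cap\operatorname{supp}\tw$ we have $y\le c_1|\xi|/2$, and, if $|X|\le d_0$,
\begin{equation}\label{height}
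y\lesssim y_+\min\big(\ell,(|\xi|/y_+)^{1/10}\big).
\end{equation}
\end{lemma}

\begin{lemma}\label{Weak}
Let $\zeta\in\cD$, and let $\cL^*$ be the adjoint of $\cL$ for $\ip\cdot\cdot$. Then $Q_\zeta=\int f\zeta^\sharp dX-\ip{\eta_0}\zeta$ satisfies
$$Q_\zeta=\ip{mR_*}\zeta+O(\ep^{1.4}),\qquad\dot Q_\zeta=\ip{mR_*}{\cL^*\zeta}+O(t^{-4}).$$
Moreover, $Q_{\zeta_j}=0$, $\ |\dot a-Ja|\le C_0t^{-4}$, and
\begin{equation}\label{eta0}
\partial_t\eta_0=\cL\eta_0+\sigma(xy)_s+O\big(t^{-4}\min(1,e^{0.99z})\big).
\end{equation}
\end{lemma}

\begin{lemma}\label{Arc}
Let $N$ be large, depending on $\alpha$ and $A$. A particle of $\Sigma\cap\cA$ has $\dot z=(1+o(1))\nu$. If $z_-+1\le z\le z_+-1$, then
\begin{equation}\label{Rdot}
\dot R=-BR+\int_{|z'-z|>\theta}\Big(\frac{\chi_0(z-z')}{2\pi(z'-z)}+k(z,z')\Big)R_*(z')\,dz'+E,
\end{equation}
where $|k|+|\partial_zk|\le C_Ae^{-|z-z'|/2}$ and $|E|\le CN\theta^\alpha+o(\nu\theta^\alpha)$. Within distance $2$ of $z_\pm$,
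\begin{equation}\label{Rend}
\dot R=-BR+O(\ell^{2/3}).
\end{equation}
Two such particles with $|z-z'|\le1$ satisfy
\begin{equation}\label{zdot}
|\dot z-\dot z'|\le C_1\nu\,(|z-z'|+\theta(z)).
\end{equation}
\end{lemma}

We fix $M=C_0$.

\smallskip
\emph{Step 5: {\rm(H1)--(H4)} persist beyond $T$.} We show that (H2) and (H3) are strict, and that particles of $\Sigma$ can leave a zone only by passing transversally to the next one in
$$\cB\to\cF\to\cA\to\cC\to\cW\qquad\text{or}\qquad\cB\to\cW.$$
Since $\Sigma$ is compact, this suffices. The wake and (H4) are covered by Lemma~\ref{Size}.

\emph{The floor.} Put $\rho=y_+/\ell$. On $\cB\setminus\cF$ we have $|v|=o(|U_1|)$ wherever $|\xi|\ge\rho$, by \eqref{Wall} and \eqref{mass}. So particles there move away from $\{|\xi|\le\rho\}$, and reach $\cF$ or $\cW$ in time $O(\log\ell)$. They start this trip, at some time $t'\geq t_0$, at height at most $e^{-t'}$. By the last bound in \eqref{std}, their height stays below $\exp(-t/\ell^{O(1)})<e^{-\sqrt t}$.

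\emph{The inequality {\rm(H3)}.} Let $|\xi|\le\rho$ and $y=h(t)$. The vertical velocity at $X$ is given by
$$\frac{\dot y}y=\kappa_2-\frac2\pi\int\frac{(x'-x)\,y'}{|X-Y|^2|X-\bar Y|^2}\,\tw(Y)\,dY.$$
In the half-disc of radius $\rho$ about $(x,0)$ we have $|\Psi|\lesssim\ep/\ell$, so $\tw=1$ there outside $\cB$. The constant $1$ on this half-disc contributes zero by symmetry, and we estimate the contribution of $1-\tw$.

A floor particle of $\Sigma$ with $|x'-x|\le\rho t^{-2}$ was subject to (H3), or to the initial bound, at most a time $O(t^{-2})$ ago. By \eqref{std} and $\log(1/h)\lesssim t\log t$, its height is at most $2h$. So in this range $1-\tw$ is supported in the strip $y'\le2h$, over which the modulus of the kernel has integral $O(1)$, by scaling. The rest of the floor in the half-disc contributes $t^{O(1)}e^{-\sqrt t}$.

Distances between $\rho$ and $y_+$ contribute $O(\log\ell)$. For $|Y-P_+|\ge y_+$ the kernel is $(x'+1)y'|Y-P_+|^{-4}+O(\rho|Y-P_+|^{-3})$. There $\tw-1_\Omega$ contributes $O(1)$, by \eqref{mass}. Altogether,
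\begin{equation}\label{strain}
\dot y/y=-\Lambda(y_+)+O(\log\ell)<\dot h/h.
\end{equation}
So no particle reaches equality in (H3).

\emph{The front.} The function $U\cdot\nabla(x-x_\Gamma(y))$ vanishes on $\Gamma$. By \eqref{Hess} and the symmetry of $\Psi$, its $x$-derivative is at most $-c\ell$ in $\cF$. On the lateral sides of $\cF$ this gives an inward velocity of at least $cy_-\ell^{-1/4}$. It dominates both $|v|\lesssim y_-\ell^{-1/3}$ and the motion of the sides. Hence particles leave $\cF$ only through the top, where $R=O(\ell^{-1/4})$. By \eqref{Rend} and $\dot z\approx\ell$,
\begin{equation}\label{entry}
R=O(\ell^{-1/4})=o(\theta^\alpha)\quad\text{on }\Sigma\cap\cA\cap\{z\le z_-+2\}.
\end{equation}

\emph{The corner.} At $z_+$ we have $\eta_0=(1+o(1))\ep$. So particles enter $\cC$, or start there, with $0.7\ep\le-\Psi\le1.3\ep$. In $\cC$ we have $\ep/2\le|\Psi|\lesssim\ell y_+y$, so $y\gtrsim y_+/\ell$. By \eqref{Hess} and \eqref{mass}, $\dot y\le-c\ell y$ there. Thus no particle leaves through the top, and none stays longer than $O(\ell^{-1}\log\ell)$. Since $|\dot\Psi|=|v\cdot\nabla\Psi|\lesssim\ep\ell^{2/3}$, the value of $\Psi$ changes by $o(\ep)$ during the stay. On $\xi=y_+$ we have $\Psi\ge0$. So the only exit is into $\cW$.

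\emph{The inequality {\rm(H2)}.} Suppose that at some time
$$|R-R'|=\Theta:=N(\Delta+\theta)^\alpha,\qquad\Delta=|z-z'|.$$
Since $\Theta\le2$, we have $\Delta+\theta\le(2/N)^{1/\alpha}$. For large $N$ this gives $\Delta\le1/2$ and $\theta/2\le\theta(z')\le2\theta$. By \eqref{entry}, both particles lie beyond $z_-+1$.

If both lie before $z_+-1$, subtract their equations \eqref{Rdot}. The terms with $k$ differ by at most $C_A(\Delta+\theta)$. The singular integrals differ by at most $C_\alpha\Theta$, by the usual proof of the H\"older bound for the Hilbert transform. Indeed, the kernel is odd, so constants may be subtracted from $R_*$. Within distance $10(\Delta+\theta)$ of the two singularities subtract $R$ and $R'$, respectively, and use \eqref{Rstar}. Farther away subtract $R$ in both integrals. There the kernels differ by $O(\Delta/r^2)$ at distance $r$, and $\Delta\int_{\Delta+\theta}^\infty Nr^{\alpha-2}dr\le C\Theta$. The mismatch of the two far domains also costs at most $C\Theta$.

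If one of the particles lies beyond $z_+-1$, use \eqref{Rend} for both, noting that $\ell^{2/3}=o(\nu\Theta)$ there. In either case, as $|B(z)-B(z')|\le C_A\nu\Delta$,
$$\frac d{dt}|R-R'|\le\Big(-A-\frac{\beta\nu}2+C_\alpha+\frac{C_A\nu}N+o(\nu)\Big)\Theta.$$
On the other hand, $w'>0$ and $\dot z>0$ give $\dot\theta\ge-C\nu\theta$ along the particle. With \eqref{zdot} this yields $\dot\Theta\ge-C\alpha\nu\Theta$, for both one-sided derivatives. Choose $\alpha$ with $C\alpha\le\beta/8$, then $A=C_\alpha$, and then $N$ so large that also $C_A/N\le\beta/8$. Then $|R-R'|-\Theta$ is strictly decreasing at the time in question, so it was positive just before. This contradicts (H2).

\emph{The sides of the arc.} Suppose that a particle of $\Sigma\cap\cA$ has $|R|=1$. Then $\frac d{dt}|R|\ge0$. By \eqref{Rstar}, the integral in \eqref{Rdot} is $O(1)$. Since $B\ge\beta\nu/2$, it follows from \eqref{Rdot}, \eqref{Rend} and \eqref{entry} that $z=O(1)$.

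Assume that this happens for a sequence of solutions with $t_0=t_0^{(i)}\to\infty$, at times $t^{(i)}$. The functions $\eta^{(i)}(\tau)=wR_*(\cdot,t^{(i)}+\tau)$, $\tau\le0$, are bounded by $w\in\cH$. Divide the formulas of Lemma~\ref{Weak} by $\ep^{1+\beta/2}/4$. We find that $\ip{\eta^{(i)}}\zeta$ is within $o(1)$ of a function whose derivative is $\ip{\eta^{(i)}}{\cL^*\zeta}+o(1)$, and that $\Pi\eta^{(i)}\to0$.

So a subsequence converges weakly in $\cH$, locally uniformly in $\tau$, to a bounded weak solution of $\partial_\tau\eta=\cL\eta$ with values in $\ker\Pi$. This solution is an orbit of the semigroup, because $\cL+\partial_s$ is bounded and hence $C_c^\infty$ is a core for $\cL^*$. If $t^{(i)}-t_0^{(i)}\to\infty$, the orbit is bounded on $(-\infty,0]$ and vanishes by Lemma~\ref{Lin}. If $t^{(i)}-t_0^{(i)}$ stays bounded, the orbit starts from zero, by Step~3. In both cases $\eta^{(i)}(0)\rightharpoonup0$.

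But by \eqref{Rstar}, $R_*$ has constant sign and $|R_*|\ge1/2$ on an interval of fixed length around the particle, and these intervals stay in a bounded set. This contradiction shows that $|R|<1$ once $t_0$ is large, uniformly in $a^0$ and $T$.

\smallskip
\emph{Step 6: the choice of $a^0$.} By Step~5, the hypotheses can fail only through (H0). If $n=0$ there is nothing to choose. Otherwise suppose that for every $a^0$ there is a first time $T(a^0)\ge t_0$ at which $|a|\ge Mt^{-3}$. When $|a|=Mt^{-3}$, Lemma~\ref{Weak} gives
$$\frac d{dt}\big(t^3|a|\big)\ge\frac{3M-C_0}t>0.$$
Hence $T$ is continuous, and $a^0\mapsto a(T)/|a(T)|$ maps the ball $|a^0|\le2Mt_0^{-3}$ continuously to the unit sphere. By \eqref{a0}, on the boundary of the ball $T=t_0$ and the map is homotopic to $a^0/|a^0|$. No such map exists. So for some $a^0$ the hypotheses hold for all $t\ge t_0$.

For this solution $\tw(-1,0,t)=0$ and, by (H3), $\tw(-1,h(t),t)=1$. Therefore $\|\nabla\omega(t)\|_\infty\ge1/(\lambda h)$. By \eqref{strain}, $\|\nabla u(t)\|_\infty\ge\Lambda(y_+)-O(\log\ell)$. Finally, $\Lambda(y_+)/\log t\to3/(2\pi)$ by \eqref{Hess}. We take $\omega_0=\omega(\cdot,t_0)$.
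\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{Geo}]
Since $\Psi$ vanishes on the axis and $\Psi/y$ vanishes on $\Gamma$, we have $\nabla\Psi(P_\pm)=0$. Expanding $G(\cdot,Y)$ to second order at $P_+$ for $|Y-P_+|>r$ gives
$$r^{-2}\Psi(P_++rX)=\Lambda(r)xy+\psi_r(X),$$
where $\psi_r$ is bounded in $C^{1,1/2}$ on bounded sets.

As $\Omega\subset\{\xi>0\}$, the function $\Lambda$ is positive and increases as $r\downarrow0$. If it were bounded, $\Omega$ would have density zero at $P_+$, and $\psi_r$ would tend to zero by dominated convergence. Then $\Psi$ would be positive in a sector, which is incompatible with density zero. So $\Lambda\to\infty$. It follows that the rescaled sets $\Omega=\{\Psi>0\}$ converge to a quadrant, which gives the asymptotics of $\Lambda$.

In a fixed annulus the rescaled curve $\Gamma$ is given by $x=-\psi_r/(\Lambda y)$. So it is a uniformly $C^{1,1/2}$ graph, tending to a vertical segment. If it is $C^{j,1/2}$, Schauder estimates make $\psi_r$ of class $C^{j+1,1/2}$ up to each side of it, and then the graph is $C^{j+1,1/2}$. All these bounds are uniform in $r$. They give \eqref{Hess} and the bounds on $\gamma$ and on $\nu$, which equals $|\Psi_x|/y$ near the ends.

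The assertion on \eqref{Ker} follows from $4\pi G=\log(1+4yy'/|X-Y|^2)$, because $yy'/|\gamma(z)-\gamma(z')|^2\approx e^{-|z-z'|}$ away from the diagonal. Reflection in vertical lines shows that $\Psi_x>0$ for $x<0$, and that $\Psi_y(x,0)$ is strictly decreasing in $|x|$. Together with \eqref{Hess} and $U\to(-W,0)$ at infinity, this gives \eqref{Wall}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Lin}]
\emph{The essential spectrum.} Identify $\cH$ with $L^2(dz)$ by $\eta\mapsto\eta/(\varpi\sqrt\nu)$. By \eqref{Ker}, $\cL+\partial_s$ becomes the sum of a truncated Hilbert transform, which is bounded and skew-adjoint, and an operator with kernel $O(e^{-|z-z'|/2})$. So $\cL$ is a bounded perturbation of the generator of translations. Since $\varpi'/\varpi\ge\beta/2$,
$$\re(\cL\eta,\eta)_\cH\le-\tfrac\beta2\|\sqrt\nu\,\eta\|_\cH^2+(\mathcal T\eta,\eta)_\cH,$$
where $\mathcal T$ is bounded and self-adjoint, with a bounded kernel.

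Let $\mathcal T_Z$ be the compression of $\mathcal T$ to $|z|\le Z$; it is compact. As $\nu\to\infty$ at both ends, for large $Z$ the right side is at most $-c\|\eta\|_\cH^2+(\mathcal T_Z\eta,\eta)_\cH$. So $\cL$ is a compact perturbation of an exponentially stable generator. By \cite[\S V.3]{EN}, its spectrum in the closed right half-plane consists of finitely many eigenvalues of finite algebraic multiplicity, and the semigroup decays exponentially on the complementary spectral subspace.

\emph{Behavior at the ends.} In this proof $\lambda$ is a spectral parameter. Let $\eta\in\cH$ solve $\cL_0\eta=\lambda\eta+\zeta$, with $\re\lambda\ge0$ and $\zeta\in\cD$. For $g=L\eta$ we have
$$\eta=g+K\eta,\qquad(\partial_s+\lambda)g=-\lambda K\eta-\zeta.$$
By \eqref{Ker}, $K$ gains one derivative in local Sobolev norms. So $|\eta|\lesssim\sqrt\nu\,\varpi$, and each bound for $\eta$ obtained below extends by induction to its $z$-derivatives.

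If a weight $\phi$ satisfies $|\phi'/\phi|\le0.99$, then $|K\eta|\lesssim\nu^{-1}\phi\sup|\eta/\phi|$. On a half-line $\pm z\ge Z$, both $1/\nu$ and $\int ds/\nu$ are $O(1/Z)$, and the values of $\eta$ off the half-line contribute $O_Z(e^{-|z|})$ to $K\eta$. We integrate the equation for $g$ in the direction in which $\phi$ increases, take $Z$ large to absorb $\sup|\eta/\phi|$, and let $\delta\downarrow0$ in the following choices of $\phi$.

On $z\le-Z$, the choice $\phi=e^{0.99z}+\delta e^{\beta z/4}$ gives $\eta=O(e^{0.99z})$. On $z\ge Z$, the choice $\phi=1+\delta e^{3\beta z}$ gives $\eta=O(1)$, and hence $K\eta=O(1/\nu)$. If moreover $\re\lambda=0$ and $g\to0$ at $+\infty$, the choice $\phi=e^{-0.99z}+\delta$ gives $\eta\in\cD$.

\emph{Nonzero eigenvalues.} Let $\lambda\ne0$, $\re\lambda\ge0$, be an eigenvalue of $\cL$. An eigenvector does not lie in $V$, and $\cL_0-\lambda$ is invertible on $V$. So it differs by an element of $V$ from an eigenvector $\eta$ of $\cL_0$. By \eqref{Id}, $\lambda\ip\eta y=\ip{L\eta}{y_s}=0$. Also $\eta\notin\mathbb Cy_s$.

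If $\re\lambda>0$, then $K\eta\in L^2(ds)$ implies $g,\eta\in L^2(ds)$. Hence $(\re\lambda)\ip\eta{L\eta}=-\re\ip{g_s}g=0$, contrary to \eqref{Pos}. So $\lambda$ is imaginary. Since $K$ is symmetric,
$$\tfrac12|g(s)|^2=\re\Big(\lambda\int_{-\infty}^s\eta\,\overline{K\eta}\,ds'\Big)\longrightarrow\re\big(\lambda\ip\eta{K\eta}\big)=0.$$
Therefore $\eta\in\cD$.

The functional $\ip\cdot{L\eta}$ vanishes on $V$ and on the range of $\cL-\lambda$, and by \eqref{Pos} it is positive on $\eta$. So there are no Jordan chains, and these functionals give the spectral projection. The form $\ip\eta{L\eta'}$, evaluated on the corresponding eigenvectors of $\cL_0$, is an inner product on the sum of the eigenspaces, for which $\cL$ is skew-adjoint. A real orthonormal basis gives $e_j$, $\zeta_j$ and $J$.

\emph{The point $\lambda=0$.} Let $\cL\eta=-\sigma(xy)_s$ with $\sigma\in\{0,1\}$. Then
$$g_s=\kappa_1y_s+\kappa_2S+\sigma(xy)_s,\qquad\kappa_i=\ip\eta{g_i}.$$
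Pairing with $y$ and using \eqref{Id} gives $\kappa_2=\sigma/3$.

If $\sigma=0$, then $g=\kappa_1y$, so $\eta\in\cD$ and $\eta+\kappa_1S/W\in\ker L$. This function is orthogonal to $y=-LS/W$, so by \eqref{Pos} it is a multiple of $y_s$. Thus $\eta\in V$, and $\eta=0$. Hence $\cL$ is invertible. For $\sigma=1$ we obtain $\eta_1$, and $\eta_1(+\infty)=g(+\infty)=\ip S1/3=q$.
\end{proof}

In the remaining proofs we put
$$\mu=\ep\min(1,e^{z/2})+m,\qquad\vartheta=\mu/\nu y^2.$$
By \eqref{sigma} and (H0), $\eta_0$ and its $z$-derivatives are $O(\mu)$; here we use the bound on the impulse from the first paragraph of the next proof. So over $[z_-,z_+]$ the part of $f$ in $\cN$ is supported in $|p|\lesssim\mu$. This strip has thickness $O(\vartheta y)$, and $\vartheta\lesssim1/\ell$. We call this the \emph{arc part} of $f$, and the rest the \emph{end part}.

\begin{proof}[Proof of Lemma~\ref{Size}]
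The impulse $\int y\omega$ of the first quadrant does not increase \cite{ISG}. Indeed, in its derivative $\int u_2\omega$ the self-interaction cancels, and the mirror image induces $u_2\le0$. So the impulse is at most $I+o(1)$, and $|\sigma|\le Ct^{-3}$, $|\partial_y\psi^{\rm far}(0)|\le Ct^{-2}$. By (H1), $\kappa_i=O(\ep)$. Hence $\lambda=1+o(1)$ and $\dot b=W+o(1)$.

\emph{Masses.} Vorticity enters $\cW$ only across the part of $\xi=-y_+$ where $-\Psi\le2\ep$. By (H4) it does so at a rate at most $4\ep$, and at heights $O(y_+/\ell)$. The initial wake has mass $O(\ep/\ell)$ and the same heights. Put
$$\tau(r)=\int_{y_+}^r\frac{dr'}{r'\log(1+1/r')}.$$
Then $\tau(r)\le C\ell^{-1}\log(r/y_+)$ for $r\le\ep^{1/4}$, and $\tau(r)\le C(r+\log\ell)$ always. By \eqref{Wall} and (H4), a wake particle with $|\xi|\le r$ has spent a time at most $C\tau(r)$ in $\cW$. Fix $c_3<W/100$ so that this time is less than $t/2$ for $r\le20c_3t$. For such $r$, the wake has mass at most $C\ep(\tau(r)+1/\ell)$ in $|\xi|\le r$.

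Within distance $r$ of $P_+$ the arc part has mass $O(\int\mu\,ds)=O(\ep\tau(r))$. In the square $|\xi|,y\le y_+$ we have $\Psi_x\gtrsim\ell y$, so $\{0\le-\Psi\le2\ep\}$ has area $O(\ep\ell^{-1}\log\ell)$ there. Near $P_-$ we have $|\cF|\lesssim y_-^2\ell^{-5/4}$ and $\mu\lesssim y_-^2(y/y_-)^\beta+\ep y^{1/2}$. The floor has area $O(e^{-\sqrt t})$. These bounds give $\|f\|_1\lesssim\ep\log\ell$ and the first estimate in \eqref{mass}, for all $r\ge y_\pm$.

\emph{Heights.} Let $|X|\le r$, where $1\le r\le10c_3t$. We use \eqref{std} for the vorticity within distance $2r$, the mass bound up to distance $20c_3t$, and the impulse beyond. This gives
$$|v|\le C\ep^{1/2}\big(r+O(\log\ell)\big)^{1/2}.$$
Since $U_2\le0$ in $\cW$, the height of a wake particle grows by at most the time integral of $|v|$. This proves \eqref{height}. It also shows that for $r\le2c_3t$ the wake has impulse at most $C\ep^{3/2}(r+O(\log\ell))^{5/2}$ in $|X|\le r$.

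Summing over dyadic $r$ with the first bound in \eqref{std}, we see that $\chi(\cdot/t)\tw1_{\{|X|>d_0\}}$ induces in $|X|\le d_0/2$ a velocity at most $C\ep^{3/2}t^{1/2}\le Ct^{-4}$. The function $\psi^{\rm far}$ is harmonic there and vanishes on the axis, and its third derivatives are at most $Ct^{-4}$. This proves \eqref{vdec}. The second estimate in \eqref{mass} follows from the first, by \eqref{std} within distance $2r$ of $P_\pm$ and a dyadic sum beyond.

The whole wake has mass $O(t_0^{-2})$, and the mirror image of $\Omega$ is at distance at least $ct$ from the quadrant. So $v=o(1)$ on $\cW$. With \eqref{mass} and \eqref{Wall} we get $|v|=o(|U_1|)$ on $\cW$. Hence (H4) is strict, and wake particles have $y=o(|\xi|)$.

\emph{The strain.} In the quadrant, the negative part of $\tw-1_\Omega$ has impulse $o(1)$. By the bound on the total impulse, so does the positive part. Thus in \eqref{sigma} the mirror image of $\Omega$ contributes $(1+o(1))\frac2\pi I(2Wt)^{-3}=(1+o(1))\ep/q$, and everything else contributes $o(t^{-3})$.

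In the original variables $\sigma=\int_{\mathbb R^2}\Phi\omega$, where $\Phi$ is smooth, $|\partial_t\Phi|\le C|y|t^{-4}$ and $|\nabla^2\Phi|\le Ct^{-4}$. Symmetrizing the Biot--Savart kernel gives $|\int\omega\,u\cdot\nabla\Phi|\le C\|\nabla^2\Phi\|_\infty\|\omega\|_1^2$. Hence $|\dot\sigma|\le Ct^{-4}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{Weak}]
Put $\eta_*=\eta_0+mR_*$, and take $\zeta$ real. Since $\operatorname{div}v=2\kappa_2$ and $U$ is tangent to $\Gamma$, the transport equation and \eqref{vdec} give
\begin{align*}
\frac d{dt}\int f\zeta^\sharp={}&\int f\big(\partial_t\zeta^\sharp+U\cdot\nabla\zeta^\sharp+v\cdot\nabla\zeta^\sharp+2\kappa_2\zeta^\sharp\big)\,dX\\
&+\int_\Gamma\zeta^\sharp\big(\partial_s(Gf+\kappa_1y+\sigma xy+\varphi)+\kappa_2S\big)\,ds.
\end{align*}
The term with $Gf$ equals $-\int f\,G(\partial_s\zeta^\sharp\,ds)\,dX$. The measure $\zeta_s\,ds$ has density $O(y^{-0.01})$ with respect to arclength. So its potential is H\"older continuous with exponent $0.98$, and it vanishes on the axis. Replacing $\zeta^\sharp$ by $\zeta$ changes this potential by $O(\ep^{0.45})$.

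Points of the arc part are within $O(\sqrt\ep)$ of $\gamma(z)$, and by \eqref{height} points of the end part have height $O(\ell\sqrt\ep)$. Also $|\nabla^j\zeta^\sharp|\lesssim y^{0.99-j}$ and $|v|\lesssim(\ep\log\ell)^{1/2}$. Therefore, up to an error $O(\ep^{0.45})$, the total factor multiplying $f$ is $(L\zeta_s)(z)$ on the arc part and zero on the end part.

Now use \eqref{Box}, $\|f\|_1\lesssim\ep\log\ell$ and $\kappa_i=\ip{\eta_*}{g_i}+O(\ep^2)$. We obtain
\begin{gather*}
\int f\zeta^\sharp=\ip{\eta_*}\zeta+O(\ep^{1.4}),\\
\frac d{dt}\int f\zeta^\sharp=\ip{\eta_*}{\cL^*\zeta}+\sigma\ip{(xy)_s}\zeta+\int_\Gamma\zeta^\sharp\varphi_s\,ds+O(\ep^{1.4}).
\end{gather*}
Note that $\ep^{1.4}=o(t^{-4})$.

For $\zeta=\zeta_j$ the first two terms on the right add up to $\ip{\eta_*-\sigma\eta_1}{\cL^*\zeta_j}=(Ja)_j+O(\ep^{1.4})$. The bounds on $\varphi$ and $\dot\sigma$ then give $|\dot a-Ja|\le C_0t^{-4}$ for large $t_0$, with $C_0$ independent of $M,\alpha,A,N$. This implies \eqref{eta0}. Subtracting \eqref{eta0} gives the formula for $\dot Q_\zeta$. Finally, $Q_{\zeta_j}=0$ is the definition of $a_j$.
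\end{proof}

\begin{proof}[Proof of Lemma~\ref{Arc}]
\emph{Negligible terms.} Put $\varrho=\sqrt m/y$. Then $\varrho\approx(y_\pm/y)^{1\pm\beta/2}$ for $\pm z\ge0$, and $\ep^{0.51}\lesssim\varrho\lesssim1$. Call a quantity \emph{negligible} if it is $O(\varrho^{1/3}\ell^{2/3})$. Such a quantity is $o(\nu\theta^\alpha)$. Indeed, $\theta^\alpha\ge(\varrho^2/\nu)^{2\alpha}$, and either $y\le\ep^{1/4}$ and $\nu\approx\ell$, or $\varrho\lesssim\ep^{1/4}$.

The quantities $\ep^{0.17}$, $e^{-|z-z_\pm|/2}$ and $(\mu/m)(\nu\vartheta)^{1/5}$ are negligible. For the last one there are three cases. If $z\ge0$, it is $O((y_+/y)^{0.39})$. If $z\le0$ and $y\le\ep^{2\beta}$, then $\mu\approx m$ and it is $O(\varrho^{2/5})$. If $z\le0$ and $y\ge\ep^{2\beta}$, it is $O(\ep^{-\beta/2+(1-4\beta)/5})$.

By \eqref{mass}, $|v|/y\lesssim\ell^{-1/3}(\nu\vartheta)^{1/5}$ on $\cA$. So \eqref{Box} gives $\dot z=(1+o(1))\nu$ and $\dot z-\nu=O((\nu\vartheta)^{1/5})$. Differentiating $R=(p-\eta_0)/m$ and using \eqref{eta0}, we get, up to negligible terms,
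$$\dot R+BR=\frac1m\Big(\dot p-\partial_sK\eta_0-\ip{\eta_0}{g_1}y_s-\ip{\eta_0}{g_2}S-\sigma(xy)_s\Big).$$
Here $\dot p=-v\cdot\nabla\Psi$, and the other terms in the bracket are $O(\mu)$. Together with \eqref{mass}, this proves \eqref{Rend}.

Now let the particle $X$ have $z_-+1\le z\le z_+-1$. By \eqref{vdec}, up to $m$ times a negligible term,
$$\dot p=\mathcal I[f]+\kappa_1y_s+\kappa_2S+\sigma(xy)_s,\qquad\mathcal I[f]=\int U(X)\cdot\nabla_XG(X,Y)f(Y)\,dY.$$
Also $\kappa_i-\ip{\eta_0}{g_i}=\ip{mR_*}{g_i}+O(\ep^2)$. These two terms contribute to the kernel $k$. It remains to compute $\mathcal I[f]$.

\emph{The end part.} We use \eqref{std}, \eqref{mass} and \eqref{height}. If $z\ge0$, the corner square and the wake induce at $X$ a velocity
$$\lesssim\sum_{r=2^jy_+,\ j\ge0}\frac{\ell^{-2/3}y_+^3(r/y_+)^{0.6}}{(y+r)^2}\lesssim\ell^{-2/3}y_+(y_+/y)^{1.4}.$$
If $z\le0$, they induce $O(\ep^{1.4})$. The front induces $O(\ell^{-1}y_-^3|X-P_-|^{-2})$, and the floor $O(e^{-\sqrt t/2})$. After multiplication by $|U|/m\approx\nu y/m$, all of these are negligible.

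Freeze the value $R$ of our particle, and put $\eta^R=\eta_0+Rm$. Split the arc part as $f_1+f_2$, where
$$f_1=1_{\{p<\eta^R\}}-1_{\{p<0\}},\qquad f_2=\tw-1_{\{p<\eta^R\}}.$$
In $\mathcal I$ we shall replace $X$, $Y$ and $dY$ by $\gamma(z)$, $\gamma(z')$ and $ds'\,dp$. We call this \emph{projecting}. Write $r=|z-z'|$. For $r\ge1$, projecting causes an error
$$\lesssim\int_{z_-}^{z_+}(1+r)e^{-r}\mu(z')\big(\vartheta(z)+\vartheta(z')\big)\,dz'\lesssim\mu\vartheta^{1/5},$$
because $\mu$ and $\mu\vartheta^{1/5}$ change by a factor $O(e^{r/2})$ over a distance $r$. For $r\le1$ we measure lengths and velocities in units of $y(z)$. A velocity $\delta$ in these units contributes $O(\nu y^2\delta)$ to $\mathcal I$.

\emph{The part $f_1$.} Put $r_0=\vartheta^{4/5}$. In the disc of radius $r_0$ about $X$, the curves $p=0$ and $p=\eta^R$ lie within $O(r_0^2)$ of two lines parallel to $U(X)$. The strip between these lines contributes nothing to the singular part of $\mathcal I$, by reflection symmetry. The discrepancy has area $O(r_0^3)$, so it induces a velocity $O(r_0^{3/2})$.

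Projecting outside the disc, and replacing the disc by $r<r_0$, costs a velocity $O(\vartheta^2/r_0)$. The regular part of $G$ in the disc contributes $O(\mu r_0)$ to $\mathcal I$, and so does the projected principal value over $r<r_0$. Since $r_0^{3/2}=\vartheta^2/r_0=\vartheta^{6/5}$,
$$\mathcal I[f_1]=\partial_sK\big(\eta^R1_{[z_-,z_+]}\big)(z)+O(\mu\vartheta^{1/5}).$$

\emph{The part $f_2$.} By (H2), $f_2$ is supported where
$$|p-\eta^R(z')|\le m(z')\min\big(2,N(r+\theta)^\alpha\big).$$
We have $m(z')\le2m(z)$ for $r\le\delta_A$, and $m(z')\le C_Am(z)$ for $r\le1$. If $N\delta_A^\alpha\ge C_A$, the support therefore has thickness at most
$$D(r)=C\theta^{1-\alpha}(r+\theta)^\alpha,\qquad r\le1.$$
The portion $r\le\theta$ has diameter at most $C\theta$, so it induces a velocity at most $C\theta$.

For $\theta\le r\le1$, projecting changes $X-Y$ by at most $CD(r)+O(\vartheta r)$. It changes $U(X)$ and the area element by relative amounts $O(\vartheta)$. The resulting error in the velocity is at most
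$$C\int_\theta^1\frac{D(r)^2}{r^2}\,dr+O(\vartheta)\int_\theta^1\frac{D(r)}r\,dr\le C\theta+O(\vartheta\theta^{1-\alpha}).$$
Since $\nu y^2\theta=mN\theta^\alpha$ and $\int f_2\,dp=m(R_*-R)$, we conclude that
$$\mathcal I[f_2]=\int_{r>\theta,\ z_-<z'<z_+}\partial_sG(\gamma(z),\gamma(z'))\,m(z')\big(R_*(z')-R\big)\,ds',$$
with an error at most $CmN\theta^\alpha+O(\mu\vartheta^{1/5})$.

Add the two formulas and divide by $m(z)$. The terms containing $R$ cancel, except for a principal value over $r<\theta$, which is $O(\theta)$. Removing the cut-off $1_{[z_-,z_+]}$ from $\eta_0$ costs $O(e^{-|z-z_-|/2}+e^{-|z-z_+|/2})$. Both errors are negligible. What remains is $m^{-1}\partial_sK\eta_0$ plus the integral of $R_*\,dz'$ over $r>\theta$ against
$$\frac{\nu(z)w(z')}{\nu(z')w(z)}\,\partial_zG(\gamma(z),\gamma(z')).$$
By \eqref{Ker}, this proves \eqref{Rdot}.

\emph{Proof of \eqref{zdot}.} By (H2), the two particles are at distance at most $d:=Cy(|z-z'|+\theta)$. On $\cA$ we have $|U+v|\le C\nu y$, $|\nabla z|\le C/y$ and $|\nabla^2z|\le C/y^2$. So it suffices to show that their velocities differ by at most $C\nu d$. Splitting the Biot--Savart integral at distance $2d$ bounds this difference by
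$$Cd\Big(1+\Big|\int_{|Y-X|>2d}\nabla_X^2\log|X-Y|\,\tw(Y)\,dY\Big|\Big),$$
where $\tw$ is extended as an odd function of $y$.

If $y\le\ep^{1/4}$, the integral is at most $C\log(1/d)\le C\ell\le C\nu$. Otherwise, the region $|Y-X|>cy$ contributes at most $C\nu$. In the remaining region we compare $\tw$ with the indicator of the half-plane tangent to $\{p<\eta^R\}$ at $X$. As in \cite{BeC}, the half-plane contributes zero. In units of $y$, at distance $r$ the two functions differ on a set of thickness at most $C(r^2+D(r))$. The difference therefore contributes at most $C\int_\theta^1(r^2+D(r))r^{-2}dr\le C$.
\end{proof}

\end{document}
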